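\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{definition}[subsection]{Definition}
\numberwithin{equation}{subsection}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\Sy}{\mathbb S}
\newcommand{\ft}{f^{\mathrm{top}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bp}{\mathbf p}
\newcommand{\bxi}{\boldsymbol\xi}
\newcommand{\bze}{\boldsymbol\zeta}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title{Hypergeometric Weyl sums and the circle method on symplectic groups}
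\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Laurent polynomial on the symplectic group defines an exponential sum over the integral points of bounded norm, which we call a hypergeometric Weyl sum. We prove that on the minor arcs this sum saves a power which grows linearly with the rank of the group. The proof is a van der Corput differencing along symplectic Kloosterman sets, made possible by a Tur\'an--Kubilius inequality over Bruhat charts. As an application, we obtain Birch's theorem for $\mathrm{Sp}_{2n}(\Z)$: a nondegenerate system of $R$ equations of degree $d$ satisfies the Hardy--Littlewood asymptotic formula once $n\geq 2^{23}4^dd^3R^2$. A local-global principle and a prime number theorem for polynomials on the group follow.
\end{abstract}

\maketitle

\section*{Introduction}

Let $n\geq2$, let $J=\smat0I{-I}0$, let $G=\mathrm{Sp}_{2n}$ be the group scheme of matrices $g$ with $g^tJg=J$, and let $\Gamma=G(\Z)$. Let $f=(f_1,\ldots,f_R)$ be a system of polynomials of degree $d\geq1$ with integer coefficients in the entries of a $2n\times 2n$ matrix, and let $\ft$ be the system of their homogeneous parts of degree $d$. Write $e(x)=e^{2\pi ix}$.

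Each $f_\nu$ restricts to a Laurent polynomial on $G$ in the sense of Fu--Li \cite{FL} and Fu--Li--Liu \cite{FLL}. For nondegenerate Laurent polynomials on reductive groups, these authors prove square root cancellation in the complete sums $\sum_{g\in G(\F_p)}e(af_\nu(g)/p)$, extending the results of Adolphson--Sperber \cite{AS} and Denef--Loeser \cite{DL} for tori. Such sums are the local data of a Diophantine problem, namely to solve $f(g)=t$ with $g\in\Gamma$. The problem itself is governed by the incomplete sum
\begin{equation}\label{eq:S}
S(\alpha)=\sum_{g\in\Gamma}w(g/T)\,e(\alpha\cdot f(g))\qquad(\alpha\in\R^R),
\end{equation}
where $w\in C_c^\infty(\mathrm M_{2n}(\R))$ is fixed and $T$ is large. We call it the \emph{hypergeometric Weyl sum}.

For $1\leq k\leq n$, let $O_k$ be the variety of matrices $M$ of rank $k$ with $M^tJM=MJM^t=0$. These are the nonzero $(G\times G)$-orbits in the cone at infinity of $G$. The limit
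\[
\int w\,\mathrm d\mu=\lim_{T\to\infty}T^{-n^2-n}\sum_{g\in\Gamma}w(g/T)
\]
exists, and $\mu$ is a smooth positive measure on $O_n(\R)$ (\cite{Mau}, or Proposition \ref{prop:count}).

\begin{definition}\label{def:nondeg}
The system $f$ is called \emph{nondegenerate} if for each $1\leq k\leq n$, the restrictions of $\ft_1,\ldots,\ft_R$ to $O_k(\C)$ have linearly independent differentials at each of their common zeros.
\end{definition}

A generic system is nondegenerate by Bertini's theorem. For $R=1$, this is the condition of \cite{FL,FLL}, read over $\C$, for the tensor powers of degree $\leq d$ of the standard representation. Indeed the Newton polytope at infinity is then $\{\sum|x_i|\leq d\}$, and the orbits attached to its proper faces are the images of the $O_k$ under $M\mapsto M^{\otimes d}$.

For $t\in\Z^R$ and a prime $p$, define
\[
\sigma_p(t)=\lim_{m\to\infty}p^{mR}\,\frac{\#\{g\in G(\Z/p^m):f(g)=t\}}{\#G(\Z/p^m)},\qquad \mathfrak S(t)=\prod_p\sigma_p(t).
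\]
Let $\mathfrak J_w$ be the density of the measure $\ft_*(w\mu)$ on $\R^R$. Our principal theorem reads as follows.

\begin{theorem}\label{thm:main}
Suppose $f$ is nondegenerate and $n\geq2^{23}4^dd^3R^2$. Then the limits $\sigma_p(t)$ exist, the product $\mathfrak S(t)$ converges absolutely, and $\mathfrak J_w$ exists and is continuous. There is $\kappa>0$ such that
\[
\sum_{g\in\Gamma,\ f(g)=t}w(g/T)=\mathfrak S(t)\,\mathfrak J_w(t/T^d)\,T^{n^2+n-dR}+O(T^{n^2+n-dR-\kappa})
\]
for $T\geq1$, uniformly in $t\in\Z^R$.
\end{theorem}

\begin{corollary}\label{cor:main}
Keep the hypotheses of Theorem \ref{thm:main}. Fix any norm on $\mathrm M_{2n}(\R)$, and let $\Gamma_T=\{g\in\Gamma:\|g\|\leq T\}$.
\begin{enumerate}[(i)]
\item There is a constant $\sigma_\infty\geq0$ such that for each $t\in\Z^R$,
\[
\#\{g\in\Gamma_T:f(g)=t\}=(\sigma_\infty\mathfrak S(t)+o(1))\,T^{n^2+n-dR}.
\]
We have $\sigma_\infty\mathfrak S(t)>0$ if $\ft$ has a nonsingular zero on $O_n(\R)$ and $f=t$ has a nonsingular solution in $G(\Z_p)$ for every $p$.
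\item Suppose $R=1$, and let $\omega_p$ be the proportion of $g\in G(\F_p)$ with $f(g)=0$. Then
\[
\sum_{g\in\Gamma_T,\ |f(g)|\ \mathrm{prime}}\log|f(g)|=\Big(\prod_p\frac{1-\omega_p}{1-1/p}+o(1)\Big)\#\Gamma_T .
\]
\end{enumerate}
\end{corollary}

Nondegeneracy is used only through a rank condition, which is much weaker. For example, we show in \ref{ss:trace} that for $n\geq2^{24}$ and every integer $t$, the number of $g\in\Gamma_T$ of trace $t$ is asymptotic to $c_tT^{n^2+n-1}$ with $c_t>0$.

On affine space, the corresponding theorem is due to Birch \cite{Birch}. Neither it nor its refinement by Rydin Myerson \cite{RM} applies here, since $G$ is cut out by $2n^2-n$ quadrics in only $4n^2$ variables. Asymptotic formulas are known for varieties which are themselves homogeneous \cite{DRS,EM,BR,EMS}, and prime number theorems for certain invariant polynomials \cite{KW}, but the variety $f=t$ in general carries no group action. For general polynomials on arithmetic groups, the known results give upper bounds with a small saving \cite{GN}, power-free values \cite{BG} and almost prime values \cite{BGS,NS}; see also \cite{SX} for $\mathrm{SL}_2$, and \cite{Wur} for symplectic matrices in boxes. Sum-product methods give a small unspecified power saving for analogues of \eqref{eq:S} along random walks \cite{BFLM,HdS}, whereas the circle method needs a saving larger than $T^{dR}$. We know of no earlier asymptotic formula for a general hypersurface section of $\mathrm{Sp}_{2n}$ with $n\geq2$, even of degree one. We do not treat the other classical groups, and we have not optimized the bound on $n$.

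Our tool is the Bruhat decomposition $g=\smat{XC}{XCY-C^{-t}}{C}{CY}$, with $X,Y$ symmetric. If $\det C$ has $2d$ large prime factors, the pairs $(X,Y)$ giving integral $g$ decompose as sums of $2d$ modular hyperbolas. Differencing once along each of them leaves a polynomial in $C$ alone, and $C$ runs over a lattice, where Birch's argument applies. The matrices without such a factorization cannot be discarded. Instead we show that, up to a power saving error, every $g$ acquires the factorization in the expected proportion of the Bruhat charts of a small family. The differencing is a relative of Heath-Brown's $q$-analogue of van der Corput's method \cite{HB}, and it is carried out on the sets underlying the symplectic Kloosterman sums of Kitaoka \cite{Kit} (see also \cite{Fel}). The use of a second moment to manufacture a factorization goes back to Daboussi and K\'atai \cite{Katai}.

In Section 1, we state the estimate for $S(\alpha)$ and deduce the above results from it. In Section 2, we prove the Tur\'an--Kubilius inequality over charts. Section 3 contains the differencing. In Section 4, we average the differenced sum over $C$ and finish the proof of the estimate. The appendix collects the geometric and lattice point lemmas.

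\section{Hypergeometric Weyl sums}

\subsection{Notation}\label{ss:notation}
Implied constants may depend on $n$, $f$, $w$ and an arbitrarily small $\eps>0$. Put $\delta=n^2+n$. The symbol $\E$ denotes an average, and the empty set has infinite codimension. Let $\Sy$ be the space of symmetric $n\times n$ matrices and $r=n(n+1)/2$ its dimension. We identify $\Sy(\Z)$ with $\Z^r$ by the entries on and above the diagonal. For $X,Y,Z\in\Sy$ and invertible $C$, put
\[
u(X)=\mat IX0I,\qquad \bar u(Z)=\mat I0ZI,
\]
\[
[X,C,Y]=u(X)\mat0{-C^{-t}}C0u(Y)=\mat{XC}{XCY-C^{-t}}{C}{CY}.
\]
An element of $G$ whose lower left block $C$ is invertible is uniquely of the form $[X,C,Y]$. For nonsingular $C\in\mathrm M_n(\Z)$, define a lattice $\Lambda_C$ and a positive integer $\iota(C)$ by
\[
\Lambda_C=\{Y\in\Sy(\Q):CY\in\mathrm M_n(\Z)\},\qquad[\Lambda_C:\Sy(\Z)]=|\det C|\,\iota(C).
\]
If $e_n\mid\cdots\mid e_1$ are the elementary divisors of $C$, the Smith normal form shows that $\iota(C)=\prod_je_j^{j-1}$.

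\subsection{The rank}\label{ss:rank}
For $g_1,g_2\in G(\C)$, $C\in\mathrm M_n(\C)$ and $z=(X,Y)\in\Sy(\C)^2$, put
\[
\mathcal F^{g_1,g_2}(C;z)=\ft\Big(g_1\mat0{XCY}00g_2\Big).
\]
Let $\Sigma(g_1,g_2)$ be the set of $(C,z)$ where the $R\times n^2$ matrix $\partial\mathcal F^{g_1,g_2}/\partial C$ has rank $<R$. It is a closed cone, so its codimension attains its maximum on a nonempty Zariski open subset $\mathcal U$ of $G\times G$. We call this maximum the \emph{rank} $\rho$ of $f$. Since $\Sigma(g_1,g_2)$ contains $\{X=0\}$, we have $\rho\leq n^2$.

For $Q\geq1$, let $\mathfrak M(Q)$ be the set of $\alpha\in(\R/\Z)^R$ such that $|\alpha-a/q|_\infty\leq QT^{-d}$ for some $1\leq q\leq Q$ and $a\in\Z^R$. The analogue of Weyl's inequality is the following.

\begin{theorem}\label{thm:weyl}
Suppose
\begin{equation}\label{eq:hyp}
\rho\geq2^{15}4^dd^3R^2\,n,
\end{equation}
and put $\eta=(2^{13}4^dd^2R)^{-1}$. For $1\leq Q\leq T$ and $\alpha\notin\mathfrak M(Q)$, we have
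\[
S(\alpha)\ll T^{\delta+\eps}Q^{-\eta\rho/n}.
\]
\end{theorem}

Its proof occupies Sections 2--4. By Proposition \ref{prop:rank}, the hypotheses of Theorem \ref{thm:main} imply $\rho\geq n^2/256$, and hence \eqref{eq:hyp}. The two deductions below use only \eqref{eq:hyp}. So \emph{Theorem \ref{thm:main} and Corollary \ref{cor:main} hold for every system satisfying \eqref{eq:hyp}.}

\subsection{Proof of Theorem \ref{thm:main}}
Put $K=4dR$, so that $\eta\rho/n\geq K\geq\max(2R+2,dR+1)$. For $q\geq1$, $a\in\Z^R$ with $\gcd(q,a)=1$, and $\beta\in\R^R$, put
\[
S_q(a)=\E_{g\in G(\Z/q)}\,e(a\cdot f(g)/q),\qquad I(\beta)=\int w\,e(\beta\cdot\ft)\,\mathrm d\mu,\qquad B=\max(q,|\beta|_\infty).
\]
Split \eqref{eq:S} into classes modulo $q$, use $T^{-d}f(g)=\ft(g/T)+O(T^{-1})$, and apply Proposition \ref{prop:count} to the function $w\,e(\beta\cdot\ft)$. We get
\begin{equation}\label{eq:major}
S(a/q+\beta T^{-d})=T^\delta S_q(a)I(\beta)+O(B^{4n^2+1}T^{\delta-\kappa_0}).
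\end{equation}
Suppose $B\geq2$, and take $T=B^N$ for a large constant $N$. Then $a/q+\beta T^{-d}\notin\mathfrak M(B/2)$. Indeed, a fraction of denominator $\leq B/2$ lying within $2BT^{-d}$ of $a/q$ equals $a/q$, and this would force $q\leq B/2$ and $|\beta|_\infty\leq B/2$. Comparing \eqref{eq:major} with Theorem \ref{thm:weyl}, we obtain
\begin{equation}\label{eq:complete}
S_q(a)I(\beta)\ll B^{-K+\eps}.
\end{equation}
In particular $I$ is integrable. Taking $\beta=0$ and a weight with $\int w\,\mathrm d\mu\neq0$, we also get $S_q(a)\ll q^{-K+\eps}$. By Fourier inversion and the Chinese remainder theorem,
\[
\mathfrak J_w(y)=\int_{\R^R}I(\beta)e(-\beta\cdot y)\,\mathrm d\beta,\qquad
\mathfrak S(t)=\sum_{q\geq1}\ \sum_{\substack{a\bmod q\\ \gcd(q,a)=1}}S_q(a)e(-a\cdot t/q).
\]
Both converge absolutely and uniformly, and $\sigma_p(t)=1+O(p^{-2})$.

Now let $T$ be arbitrary. The sum in the theorem is $\int S(\alpha)e(-\alpha\cdot t)\,\mathrm d\alpha$, taken over $(\R/\Z)^R$. The complement of $\mathfrak M(T)$ contributes $O(T^{\delta-K+\eps})$. For $Q\leq T$, the set $\mathfrak M(2Q)\setminus\mathfrak M(Q)$ has measure $O(Q^{2R+1}T^{-dR})$, and so contributes $O(T^{\delta-dR+\eps}Q^{-1})$. Let $Q_0$ be a sufficiently small fixed power of $T$. By dyadic summation, the complement of $\mathfrak M(Q_0)$ contributes $O(T^{\delta-dR+\eps}Q_0^{-1})$. The arcs forming $\mathfrak M(Q_0)$ are disjoint for large $T$. On them we use \eqref{eq:major}, and then complete the sum over $q$ and the integral over $\beta$ by \eqref{eq:complete}. This gives the main term, with an error $O(T^{\delta-dR}Q_0^{-1/2})$. \qed

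\subsection{Proof of Corollary \ref{cor:main}}
(i) The functional $w\mapsto\mathfrak J_w(0)$ is positive, so it is a Radon measure. This measure is homogeneous of degree $\delta-dR>0$, and therefore gives mass zero to spheres. Let $\sigma_\infty$ be the mass of the unit ball. The asymptotic formula follows by approximating the ball from inside and outside by smooth weights. A nonsingular zero of $\ft$ on $O_n(\R)$ can be rescaled into the open unit ball, and then $\sigma_\infty>0$ by the implicit function theorem. A nonsingular solution in $G(\Z_p)$ gives $\sigma_p(t)>0$ by Hensel's lemma.

(ii) Multiply the formula of Theorem \ref{thm:main} by $\log|t|$, and sum over $t\ll T^d$ with $|t|$ prime. The error terms give $O(T^{\delta-\kappa})$. The function $\mathfrak J_w$ is continuous, has compact support, and has integral $\int w\,\mathrm d\mu$. By the prime number theorem in arithmetic progressions, for $\gcd(q,a)=1$ we have
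\[
T^{-d}\sum_{|t|\ \mathrm{prime}}\log|t|\;e(-at/q)\,\mathfrak J_w(t/T^d)\longrightarrow m(q)\int w\,\mathrm d\mu,
\]
where $m(q)$ is the mean of $e(t/q)$ over the units $t$ modulo $q$. The function $m$ is multiplicative, equals $-1/(p-1)$ at a prime $p$, and vanishes at higher prime powers. The series for $\mathfrak S(t)$ converges uniformly, so the resulting constant is
\[
\sum_qm(q)\sum_aS_q(a)=\prod_p\Big(1-\frac{p\omega_p-1}{p-1}\Big)=\prod_p\frac{1-\omega_p}{1-1/p}.
\]
We pass from smooth weights to the ball as in (i). \qed

\subsection{The trace}\label{ss:trace}
Let $f(g)=\mathrm{Tr}(g)$. We have $\smat0M00J^{-1}=\smat M000$, so Lemma \ref{lem:rank} (ii) gives $\rho\geq n^2/128$. Thus \eqref{eq:hyp} holds for $n\geq2^{24}$. Let $g$ act by $\smat{t-2n+2}{-1}10$ on the first hyperbolic plane and trivially on the others. Then $\mathrm{Tr}(g\,u(sE_{11}))=t+s$, so $g$ is a nonsingular solution at every prime. A matrix $\smat M000$ with $M$ invertible of trace zero is a nonsingular zero on $O_n(\R)$. This proves the assertion made in the introduction.

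\section{Calculation on Bruhat charts}

From now on we assume \eqref{eq:hyp}. An \emph{invariant derivative} of a function on $G(\R)$ is the result of applying to it a fixed finite sequence of left or right invariant vector fields. We call a smooth weight $\varpi$ on $G(\R)$, depending on $T$, \emph{admissible} if $\varpi$ and each of its invariant derivatives is $O(1)$, and every $g$ in its support has the form $[X,C,Y]$ with
\[
\|g\|\ll T,\qquad\|X\|,\ \|Y\|,\ \|C^{-1}\|\ll1,\qquad Y-I\ \text{positive semidefinite}.
\]

\begin{proposition}\label{prop:pivot}
It suffices to prove Theorem \ref{thm:weyl} for the sums
\[
S=\sum_{g\in\Gamma}\varpi(g)\,e(\alpha\cdot f(g)),
\]
where $\varpi$ is admissible and $\Sigma(1,1)$ has codimension $\rho$.
\end{proposition}

\begin{proof}
Let $c(g)$ be the determinant of the lower left block of $g$, and let $E$ be the finite dimensional real vector space spanned by the two-sided translates of $c$. The set $\Gamma^2\cap\mathcal U$ is Zariski dense in $G\times G$. So $E$ is spanned by functions
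\[
c_j(g)=c(\gamma_j^{-1}g\gamma_j'^{-1})\quad(1\leq j\leq m),\qquad(\gamma_j,\gamma'_j)\in\Gamma^2\cap\mathcal U.
\]
The function $N=(\sum c_j^2)^{1/2}$ has no zero, and each element of $E$ is $O(N)$. Choose a smooth $\psi\geq0$ which vanishes near $0$ and equals $1$ for $|x|\geq m^{-1/2}$. The functions $\chi_j=\psi(c_j/N)/\sum_i\psi(c_i/N)$ form a partition of unity. Their invariant derivatives are bounded, because $E$ is stable under invariant differentiation. The invariant derivatives of $w(g/T)$ are also bounded, uniformly in $T$.

Insert $\chi_j$ in \eqref{eq:S} and substitute $\gamma_jg\gamma_j'$ for $g$. The new system of polynomials has the same rank, and $\Sigma(1,1)$ now has codimension $\rho$. On the support of the new weight we have $c(g)\neq0$, and $c(g_1gg_2)\ll|c(g)|$ for bounded $g_1,g_2$. For $g=[X,C,Y]$ and $v\in\R^n$, we have
\begin{equation}\label{eq:det}
c(g\,\bar u(vv^t))=c(g)(1+v^tYv),\qquad c(\bar u(vv^t)\,g)=c(g)(1+v^tXv).
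\end{equation}
So $X$ and $Y$ are bounded. Moreover
\[
c\big(\bar u(E_{ii})\,u(-X)\,g\,u(-Y)\,\bar u(E_{jj})\big)=c(g)\big(1-(C^{-1})_{ji}^2\big),
\]
so $C^{-1}$ is bounded. Finally substitute $g\,u(-kI)$ for $g$, where $k$ is a large fixed integer. This translates the range of $Y$ by $kI$, and does not change $\mathcal F^{1,1}$.
\end{proof}

\subsection{Parameters}\label{ss:par}
Fix $1\leq Q\leq T$ and $\alpha\notin\mathfrak M(Q)$. We may assume $Q$ exceeds a large constant, since $S\ll T^\delta$ by Proposition \ref{prop:count}. Put
\[
\theta=\frac1{8dR},\qquad P=Q^{\theta n/(8d)},\qquad\Delta=P^{\rho/(8n^2)}=Q^{\theta\rho/(64dn)},\qquad H=\Delta^{1/(7\cdot4^dn)}.
\]
From \eqref{eq:hyp} and $\rho\leq n^2$ we get $\rho\geq2n$ and $n\geq4^d$. Hence
\begin{equation}\label{eq:par}
\Delta\leq P^{1/8},\quad\Delta\leq Q^{\theta\rho/2^{d+1}},\quad H^{3n}\leq P,\quad H\leq Q^\theta,\quad P^{8d}\leq T^{n/8}.
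\end{equation}
For $1\leq i\leq2d$, let $\mathcal P_i$ be the set of primes in $(2^{i-1}P,2^iP]$. We write $\bp=(p_1,\ldots,p_{2d})$ for an element of $\prod\mathcal P_i$, and $q=p_1\cdots p_{2d}$. Then $q\asymp P^{2d}$ and $q^{4/n}\asymp Q^\theta$. For an integer $m$, put
\[
\tau(m)=\E_\bp\,q\,1_{q\mid m}=1+\E_\bp\sum_{a\bmod q,\ a\neq0}e(am/q).
\]
If $0<|m|\leq T^{O(1)}$, then $\tau(m)\ll T^\eps$. Let $\mathcal V$ be a set of representatives, up to sign, of the primitive $v\in\Z^n$ with $|v|\leq H$. We have $\#\mathcal V\asymp H^n$. Put
\[
S_v=\sum_{g\in\Gamma}\varpi(g)\,\tau\big(c(g\,\bar u(vv^t))\big)\,e(\alpha\cdot f(g)).
\]

\begin{proposition}\label{prop:TK}
We have $S=\E_{v\in\mathcal V}S_v+O(T^{\delta+\eps}H^{-n/2})$.
\end{proposition}

\begin{proof}
Let $C\in\mathrm M_n(\Z)$ be nonsingular with $\|C\|\ll T$, and put $c=\det C$. The linear form $\ell_v(Y)=c\,v^tYv$ is integral on $\Lambda_C$. Put
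\[
\Omega(C,Y)=\E_v\,\tau(c+\ell_v(Y))\qquad(Y\in\Lambda_C).
\]
If $[X,C,Y]\in\Gamma$, then $Y\in\Lambda_C$, and $(C,Y)$ determines $X$ modulo $\Sy(\Z)$. By \eqref{eq:det}, it therefore suffices to prove
\begin{equation}\label{eq:TK}
\sum_C\sum_Y|\Omega(C,Y)-1|\ll T^{\delta+\eps}H^{-n/2},
\end{equation}
where $Y$ runs over the positive definite elements of $\Lambda_C$ in a fixed bounded set. There are $O(T^n\iota(C))$ such $Y$, and $\Omega(C,Y)\ll T^\eps$ for each of them.

Let $\mathcal W$ be the set of integral linear forms on $\Sy$ which, for some $\bp,\bp'$, some $v,v'\in\mathcal V$ and some $b,b'\in\Z$, have coefficients of absolute value $<qq'/2$ and are congruent modulo $qq'$ to
\[
Y\mapsto q'b\,v^tYv+qb'\,v'^tYv'.
\]
Then $\#\mathcal W\ll H^{2n}P^{8d}$. Call $C$ \emph{exceptional} if one of the following holds:
\begin{enumerate}[(a)]
\item for some $p\in\bigcup\mathcal P_i$, either $p^2\mid c$, or there are a nonzero $\zeta\in\F_p^n$ and $v\in\mathcal V$ with $C\zeta=0$ and $v\cdot\zeta=0$;
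\item some nonzero $W\in\mathcal W$ lies in the dual lattice $\Lambda_C^*$.
\end{enumerate}
In case (a), the rows of $C$ lie in one of $O(p^{2n-2})$ lattices of index $p^2$, or in one of $O(H^np^{n-2})$ lattices of index $p$. We apply Lemma \ref{lem:matrices} (ii), with its parameter $H$ equal to $1$, in case (a), and Lemma \ref{lem:quadric} in case (b). By \eqref{eq:par}, the number of exceptional $C$ is
\[
\ll T^{n^2}\big(H^nP^{-1}+H^{2n}P^{8d}T^{1-n+\eps}\big)\ll T^{n^2+\eps}H^{-n}.
\]
By the Cauchy--Schwarz inequality and Lemma \ref{lem:matrices} (iii), they contribute an acceptable amount to \eqref{eq:TK}.

Suppose $C$ is not exceptional. Choose a Schwartz function $k\geq0$ on $\Sy(\R)$ which is $\geq1$ on our bounded set, with $\hat k$ supported in $(-\frac12,\frac12)^r$. Expanding the square and applying Poisson summation, we get
\[
\sum_{Y\in\Lambda_C}k(Y)|\Omega(C,Y)-1|^2\leq[\Lambda_C:\Sy(\Z)]\ \E_{v,v',\bp,\bp'}\sum_{a,a'\neq0}\ \sum_{\lambda\in\Lambda_C^*}|\hat k(\lambda-\ell)|,
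\]
where $\ell=\frac aq\ell_v-\frac{a'}{q'}\ell_{v'}$. If $\hat k(\lambda-\ell)\neq0$, then $qq'(\lambda-\ell)$ belongs to both $\mathcal W$ and $\Lambda_C^*$. Since (b) fails, $\lambda=\ell$. So we must count the nonzero elements of the group
\[
A=\{(a,a')\in\Z/q\times\Z/q':\ell\in\Lambda_C^*\}.
\]

Let $p\mid qq'$. The form $\ell_v$ is nonzero modulo $p$ on $\Lambda_C$. For $p\nmid c$, this holds because $v$ is primitive. For $p\mid c$, take $\zeta\not\equiv0$ with $C\zeta\equiv0\pmod p$. Then $\zeta\zeta^t/p\in\Lambda_C$, and $\ell_v(\zeta\zeta^t/p)=(c/p)(v\cdot\zeta)^2$ is prime to $p$ since (a) fails. Hence the $p$-part of $A$ is trivial unless $p\mid\gcd(q,q')$, and it always has order at most $p$. If $v\neq v'$, then $v$ and $v'$ are independent modulo $p$, as $H^2<P$. If in addition $p\nmid c$, then $\ell_v$ and $\ell_{v'}$ are independent modulo $p$, and the $p$-part is trivial. Thus $\#A\leq\gcd(q,q')$ always, and $\#A\leq\gcd(q,q',c)$ if $v\neq v'$.

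Since $\#\mathcal P_i\gg P/\log P$, we have
\[
\E_{\bp,\bp'}\gcd(q,q')\ll T^\eps,\qquad\E_{\bp,\bp'}\gcd(q,q',c)=1+O(T^\eps P^{-1}).
\]
So the mean of $\#A-1$ is $O(T^\eps H^{-n})$. By the Cauchy--Schwarz inequality, the inner sum in \eqref{eq:TK} is $O(T^{n+\eps}\iota(C)H^{-n/2})$. We sum over $C$ by Lemma \ref{lem:matrices} (iii).
\end{proof}

\subsection{Change of chart}\label{ss:chart}
Fix $v\in\mathcal V$ and put $Z=vv^t$. Let $g=[X_1,C_1,Y_1]$ lie in the support of $\varpi$, and put $s=1+v^tY_1v\geq1+|v|^2$. A direct calculation gives $g\,\bar u(Z)=[X,C,Y]$ with
\begin{equation}\label{eq:chart}
C=C_1+(C_1Y_1v)v^t,\qquad X=X_1-s^{-1}C_1^{-t}ZC_1^{-1},\qquad Y=Y_1-s^{-1}Y_1ZY_1.
\end{equation}
If $g\in\Gamma$, then $C$ belongs to the set $\mathcal C_v$ of Lemma \ref{lem:matrices}. For $C\in\mathcal C_v$ and $z=(X,Y)\in\Sy(\R)^2$, put
\[
F_C(z)=\varpi([X,C,Y]\,\bar u(-Z)),\qquad\phi_C(z)=\alpha\cdot f([X,C,Y]\,\bar u(-Z)).
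\]
Then
\begin{equation}\label{eq:Sv}
S_v=\E_\bp\ q\sum_{C\in\mathcal C_v,\ q\mid\det C}S_v(C),\qquad S_v(C)=\sum_{z:\ [X,C,Y]\in\Gamma}F_C(z)\,e(\phi_C(z)).
\end{equation}
The polynomial $\phi_C$ has degree $\leq2d$. Its part of degree $2d$ is $\alpha\cdot\mathcal F_v(C;z)$, where $\mathcal F_v=\mathcal F^{1,\bar u(-Z)}$.

\begin{lemma}\label{lem:weight}
The function $F_C$ is supported in a fixed bounded set, and $\|\widehat{F_C}\|_{L^1}\ll1$, uniformly in $v$ and $C$.
\end{lemma}

\begin{proof}
By \eqref{eq:chart}, $X$ and $Y$ are bounded on the support. Since $Yv=s^{-1}Y_1v$, so are
\[
ZY=s^{-1}ZY_1\qquad\text{and}\qquad ZYZ-Z=-s^{-1}Z.
\]
Fix $(X_0,Y_0)$ in the support, and put $g_0=[X_0,C,Y_0]\,\bar u(-Z)$. Then
\[
F_C(X_0+X',Y_0+Y')=\varpi\big(u(X')\,g_0\exp N(Y')\big),\qquad N(Y')=\mat{-Y'Z}{Y'}{-ZY'Z}{ZY'}.
\]
The matrices $N(Y')$ form an abelian Lie subalgebra of $\mathfrak{sp}_{2n}(\R)$. Equip the space of pairs $(X',Y')$ with the Euclidean norm $(\|X'\|^2+\|N(Y')\|^2)^{1/2}$. For this norm our function is supported in a ball of radius $O(1)$, by the bounds above. Its derivatives of each order are $O(1)$, because $\varpi$ is admissible. So its Fourier transform has $L^1$-norm $O(1)$. That norm is unchanged by affine changes of variables.
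\end{proof}

\section{Differencing on Kloosterman sets}

For nonsingular $C\in\mathrm M_n(\Z)$, the \emph{Kloosterman set} of $C$ is
\[
\mathcal K(C)=\{(X,Y)\in\Sy(\Q)^2:[X,C,Y]\in\Gamma\}/\Sy(\Z)^2 .
\]
Since $Y$ determines the class of $X$, we have $\#\mathcal K(C)\leq|\det C|\,\iota(C)$. Integrality is a local condition. So under the primary decomposition of $\Q/\Z$, the set $\mathcal K(C)$ is the product of the sets $\mathcal K_p(C)$ defined in the same way over $\Z_p$.

\begin{lemma}\label{lem:hyperbola}
Suppose $p\,\|\det C$. There are nonzero $\xi,\zeta\in\F_p^n$ with $\xi^tC=0$ and $C\zeta=0$ such that
\[
\mathcal K_p(C)=\{(x\,\xi\xi^t/p,\ y\,\zeta\zeta^t/p):x,y\in\F_p,\ xy=1\}.
\]
Each nonzero class is a difference of two elements of $\mathcal K_p(C)$ in at most two ways.
\end{lemma}

\begin{proof}
Write $C=k_1C_0k_2$, with $k_1,k_2\in\mathrm{GL}_n(\Z_p)$ and $C_0=\mathrm{diag}(1,\ldots,1,p)$. Then $[X,C,Y]$ is $p$-integral if and only if $[k_1^tXk_1,C_0,k_2Yk_2^t]$ is. So we may assume $C=C_0$. The matrices $XC_0$ and $C_0Y$ are integral exactly when $X\equiv xE_{nn}/p$ and $Y\equiv yE_{nn}/p$ modulo $\Sy(\Z_p)$. In that case $XC_0Y-C_0^{-t}\equiv(xy-1)E_{nn}/p$. For the last assertion, note that if $x\neq x'$, the pair $(x-x',x^{-1}-x'^{-1})$ determines $x-x'$ and $xx'$.
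\end{proof}

\subsection{The differenced sum}\label{ss:theta}
Fix $v$ and $\bp$. For $\zeta\in\mathbb P^{n-1}(\F_p)$, let $\Sy_p(\zeta)=\Sy(\Z)+\Z\,\zeta\zeta^t/p$. Given $\bxi=(\xi_i)$ and $\bze=(\zeta_i)$ in $\prod_i\mathbb P^{n-1}(\F_{p_i})$, put
\[
\Lambda_i=\Sy_{p_i}(\xi_i)\times\Sy_{p_i}(\zeta_i)\subset\R^{2r}.
\]
This lattice contains $\Z^{2r}$ with index $p_i^2$. Let $\nu_i$ be the law of the difference of two independent uniform points of $\Lambda_i\cap[0,2)^{2r}$. Then $\nu_i(h)\ll p_i^{-2}$ for all $h$. For $h\in\Lambda_i\cap(-1,1)^{2r}$ we also have $\nu_i(h)\gg p_i^{-2}$, because the cube $[0,2)^{2r}$ and its translate by $h$ have a unit cube in common.

For $h=(h_1,\ldots,h_{2d})\in(\R^{2r})^{2d}$, let
\[
\Phi(C;h)=\partial_{h_1}\cdots\partial_{h_{2d}}\mathcal F_v(C;\cdot).
\]
This is a system of $R$ forms of degree $d$ in $C$, and it is linear in each $h_i$. Define
\[
\Theta_{\bxi,\bze}(C)=\E_{h_i\sim\nu_i}\,e(\alpha\cdot\Phi(C;h)).
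\]
We will use the following remark. If $h_j$ is a difference of two independent identically distributed variables and the other $h_i$ are fixed, then the mean of $e(\alpha\cdot\Phi(C;h))$ over $h_j$ lies in $[0,1]$. In particular $0\leq\Theta_{\bxi,\bze}(C)\leq1$ for \emph{every} matrix $C$.

\begin{proposition}\label{prop:diff}
For $C\in\mathcal C_v$, we have $S_v(C)\ll|\det C|\,\iota(C)$. Suppose $p_i\,\|\det C$ for all $i$, and let $\xi_i$ and $\zeta_i$ be the left and right kernels of $C$ modulo $p_i$. Then
\[
S_v(C)\ll|\det C|\,\iota(C)\,\big(\Theta_{\bxi,\bze}(C)+P^{-1}\big)^{4^{-d}}.
\]
\end{proposition}

\begin{proof}
The first bound follows from Lemma \ref{lem:weight}. For the second, let $Z_i\subset\Lambda_i\cap[0,1)^{2r}$ be the set of representatives of $\mathcal K_{p_i}(C)$. It has $p_i-1$ elements. The points $z$ in \eqref{eq:Sv} are uniquely the sums
\[
z=z_0+z_1+\cdots+z_{2d},
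\]
where $z_i\in Z_i$ for $i\geq1$, and $z_0$ runs over the rational points whose class lies in $\prod_{p\nmid q}\mathcal K_p(C)$. Only bounded $z_0$ contribute, and their number is $O(\#\mathcal K(C)/\prod\#Z_i)$. Expand $F_C$ as a Fourier integral. By Lemma \ref{lem:weight},
\[
S_v(C)\ll\#\mathcal K(C)\ \sup_{z_0,\lambda}\Big|\E_{z_i\in Z_i}\,e\big(\phi_C(z_0+\textstyle\sum z_i)+\lambda\cdot\sum z_i\big)\Big|.
\]
Apply the Cauchy--Schwarz inequality once in each of $z_1,\ldots,z_{2d}$, as in the definition of the box norms (cf.\ \cite{Gow}). The phase has degree $\leq2d$, so only its part of degree $2d$ survives. The $4^d$-th power of the last absolute value is thus at most
\[
\E_{h_i\sim\nu'_i}\,e(\alpha\cdot\Phi(C;h)),
\]
where $\nu_i'$ is the law of the difference of two independent uniform points of $Z_i$.

We have $\nu_i'(0)=1/(p_i-1)$. By Lemma \ref{lem:hyperbola}, $\nu'_i(h)\leq2/(p_i-1)^2\ll\nu_i(h)$ for every other $h$ in its support. By the remark in \ref{ss:theta}, the mean over the variables other than $h_i$ is a function of $h_i$ with values in $[0,1]$. So we may replace $\nu_i'$ by $\nu_i$, at the cost of a constant factor and an error $O(P^{-1})$. We do this successively for $i=1,\ldots,2d$.
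\end{proof}

\section{Calculation on the differenced sum}

We keep $v$ and $\bp$ fixed. For $x=(x_1,\ldots,x_{d-1})\in\mathrm M_n(\C)^{d-1}$ and $h\in(\C^{2r})^{2d}$, consider the $R\times n^2$ matrix
\[
\Psi(x;h)=\partial_{x_1}\cdots\partial_{x_{d-1}}\frac{\partial\Phi}{\partial C}(\,\cdot\,;h).
\]
Let $\Sigma_h=\{x:\operatorname{rank}\Psi(x;h)<R\}$, and let $\mathcal H$ be the set of $h$ for which $\Sigma_h$ has codimension $<\rho/4$. When $d=1$, the space of $x$ is a point, and $\mathcal H$ is the set of $h$ with $\Sigma_h\neq\emptyset$. We say that an algebraic set has \emph{bounded complexity} if it is defined by $O(1)$ equations of degree $O(1)$.

\begin{lemma}\label{lem:H}
The set $\mathcal H$ is closed, has bounded complexity, and has codimension $\geq\rho/4$.
\end{lemma}

\begin{proof}
The sets $\Sigma_h$ are cones, so the pairs $(v,h)$ with $h\in\mathcal H$ form a closed algebraic set. This gives the first two assertions.

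We have $\smat0M00\bar u(-Z)=\smat{-MZ}M00$. So $\mathcal F_v=\mathcal F^{1,1}$ on the linear subspace $\{Yv=0\}$, which has codimension $n$. The cones $\Sigma(1,\bar u(-Z))$ and $\Sigma(1,1)$ therefore have the same intersection with this subspace. Hence the first has codimension $\geq\rho-n\geq\rho/2$.

Let $\tilde\Sigma=\{(x,h):x\in\Sigma_h\}$. On the diagonal $x_1=\cdots=x_{d-1}=C$, $h_1=\cdots=h_{2d}=z$, the matrix $\Psi$ is a nonzero constant multiple of $\partial\mathcal F_v/\partial C$. Since $\tilde\Sigma$ is a cone, its codimension is at least that of its intersection with the diagonal inside the diagonal. So $\tilde\Sigma$ has codimension $\geq\rho/2$. The last assertion follows by considering the projection to $h$.
\end{proof}

\subsection{Birch's inequality}
We quote the following consequence of Weyl differencing and Davenport's shrinking lemma \cite[Lemmas 2.1--2.4]{Birch}. Let $d\geq2$, let $\phi$ be a real polynomial of degree $\leq d$ in $N$ variables, and put $\phi_j(y)=\partial_{y_1}\cdots\partial_{y_{d-1}}\partial_j\phi$ for $y\in(\Z^N)^{d-1}$. For an integer $L$ and $1\leq L_0\leq L$,
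\begin{equation}\label{eq:birch}
\big|\E_{m\in\{1,\ldots,L\}^N}e(\phi(m))\big|^{2^{d-1}}\ll L^\eps L_0^{-(d-1)N}\,\#\mathcal N,
\end{equation}
where $\mathcal N$ is the set of $y$ with $|y|_\infty\leq L_0$ and $\|\phi_j(y)\|_{\R/\Z}<L_0^{d-1}L^{-d}$ for all $j$. The implied constant depends only on $d$, $N$ and $\eps$.

In the next statement, \emph{good} tuples are those of Lemma \ref{lem:good}.

\begin{proposition}\label{prop:theta}
Suppose $\bxi$ and $\bze$ are good, and let
\[
\mathcal L=\{C\in\mathrm M_n(\Z):\xi_i^tC\equiv0,\ C\zeta_i\equiv0\pmod{p_i}\text{ for all }i\}.
\]
Then
\[
\sum_{C\in\mathcal L\cap\mathcal C_v}\Theta_{\bxi,\bze}(C)\ll H^{2n}T^{n^2+\eps}q^{1-2n}\Delta^{-1}.
\]
\end{proposition}

\begin{proof}
The lattice $\mathcal L$ has index $q^{2n-1}$. It contains $yy'^t$ for all $y\in\mathcal M(\bxi)$ and $y'\in\mathcal M(\bze)$. By Lemma \ref{lem:good}, it therefore contains independent vectors $b_1,\ldots,b_{n^2}$ of length $O(q^{4/n})=O(Q^\theta)$.

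Put $L=\lfloor TQ^{-\theta}\rfloor$ and $L_0=Q^\theta\leq L$. Let $m$ be the sum of $n^2$ independent uniform points of $\{1,\ldots,L\}^{n^2}$. As $\Theta=\Theta_{\bxi,\bze}$ is nonnegative,
\[
\sum_{C\in\mathcal L\cap\mathcal C_v}\Theta(C)\leq\sum_{C_0}\E_m\,\Theta\big(C_0+\textstyle\sum m_jb_j\big),
\]
where $C_0$ runs over the points of $\mathcal L$ within $O(T)$ of $\mathcal C_v$. By Lemma \ref{lem:matrices} (i), there are $O(H^{2n}T^{n^2}q^{1-2n})$ of them. It remains to show, for each $C_0$, that
\begin{equation}\label{eq:goal}
\E_{h_i\sim\nu_i}\big|\E_m\,e\big(\alpha\cdot\Phi(C_0+\textstyle\sum m_jb_j;h)\big)\big|\ll T^\eps\Delta^{-1}.
\end{equation}

By Lemma \ref{lem:good}, the lattice $\prod\Lambda_i$ is spanned over $\R$ by lattice vectors of length $O(P^{-1/(2r)})$. Its covolume is $q^{-2}$, and each of its points has probability $O(q^{-2})$. By Lemmas \ref{lem:H} and \ref{lem:variety}, the probability that $h\in\mathcal H$ is $O(P^{-\rho/(8r)})=O(\Delta^{-1})$.

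Fix $h\notin\mathcal H$ in the support of $\prod\nu_i$, and write $h_i=(X_i,Y_i)$. For $C\in\mathcal L$, the matrices $X_iC$ and $CY_j$ are integral. For $i\neq j$, the matrix $X_iCY_j$ has denominator dividing both $p_i$ and $p_j$, so it is integral too. Now $\Phi(C;h)$ is the coefficient of $s_1\cdots s_{2d}$ in
\[
\ft\mat{-MZ}M00,\qquad M=\sum_{i\neq j}s_is_jX_iCY_j,
\]
since terms with $i=j$ cannot contribute. Hence $\Phi(\sum m_jb_j;h)$ is a system of forms of degree $d$ in $m$ with \emph{integer} coefficients of size $O(H^{2d}Q^{d\theta})$.

Express $x_1,\ldots,x_{d-1}$ and $\Psi$ in the basis $b_j$. If the coordinates $y$ of $x$ are integers of absolute value $\leq L_0$, then the entries $\Psi_{\nu j}$ are integers of size $O(Q^{4d\theta})$. Suppose moreover that
\begin{equation}\label{eq:small}
\Big\|\sum_\nu\alpha_\nu\Psi_{\nu j}\Big\|_{\R/\Z}<(L_0/L)^d\qquad\text{for all }j.
\end{equation}
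The right side is $O(Q^{2d\theta}T^{-d})$. If $\Psi$ had rank $R$, Cramer's rule applied to a nonzero $R\times R$ minor would give an integer $1\leq q_0\ll Q^{4dR\theta}=Q^{1/2}$ and $a\in\Z^R$ with $|q_0\alpha-a|\ll Q^{1/2}T^{-d}$. As $Q$ is large, this contradicts $\alpha\notin\mathfrak M(Q)$. So \eqref{eq:small} implies $x\in\Sigma_h$.

Suppose $d\geq2$. By Lemma \ref{lem:variety}, at most $O(L_0^{(d-1)n^2-\rho/4})$ tuples $y$ satisfy \eqref{eq:small}. Apply \eqref{eq:birch} to one of the summands of $m$, with the others fixed. The mean over $m$ in \eqref{eq:goal} is then $O(T^\eps Q^{-\theta\rho/2^{d+1}})$.

Suppose $d=1$. Then $\Sigma_h$ is empty, so \eqref{eq:small} fails for some $j$. Each of the $n^2$ summands of $m$ then contributes a factor $O(L_0^{-1})$, by the bound for geometric series. The mean is $O(Q^{-\theta n^2})$.

In both cases \eqref{eq:goal} follows from \eqref{eq:par}.
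\end{proof}

\begin{proposition}\label{prop:Sv}
For every $v\in\mathcal V$, we have $S_v\ll T^{\delta+\eps}H^{-n}$.
\end{proposition}

\begin{proof}
Let $C\in\mathcal C_v$ with $q\mid\det C$. Call $C$ \emph{regular} for $\bp$ if $p_i\,\|\det C$ for all $i$ and its tuples of kernels $\bxi$, $\bze$ are both good. Put $\vartheta(C,\bp)=\Theta_{\bxi,\bze}(C)+P^{-1}$ in that case, and $\vartheta(C,\bp)=1$ otherwise. By Proposition \ref{prop:diff} and Lemma \ref{lem:matrices} (i),
\[
S_v(C)\ll H^2T^n\iota(C)\,\vartheta(C,\bp)^{4^{-d}}.
\]
We claim that for each $\bp$,
\begin{equation}\label{eq:vartheta}
q\sum_{C\in\mathcal C_v,\ q\mid\det C}\vartheta(C,\bp)\ll H^{4n}T^{n^2+\eps}\Delta^{-1}.
\end{equation}
We use Lemma \ref{lem:matrices} (ii) three times. There are $O(q^{n-1})$ lattices of index $q$, so the terms $P^{-1}$ contribute $O(H^{4n}T^{n^2}P^{-1})$. If $p_i^2\mid\det C$, the rows of $C$ lie in one of $O((qp_i)^{n-1})$ lattices of index $qp_i$, and we get the same contribution. If $\bze$ or $\bxi$ is not good, the rows or the columns of $C$ lie in one of $O(P^{-1/2}q^{n-1})$ lattices of index $q$, by Lemma \ref{lem:good}. These $C$ contribute $O(H^{4n}T^{n^2}P^{-1/2})$. Finally there are $O(q^{2n-2})$ good pairs $(\bxi,\bze)$, and Proposition \ref{prop:theta} applies to each. This proves the claim.

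By Lemma \ref{lem:matrices} (iii), we also have
\[
\E_\bp\ q\sum_{C\in\mathcal C_v,\ q\mid\det C}\iota(C)^2=\sum_{C\in\mathcal C_v}\tau(\det C)\,\iota(C)^2\ll H^{4n}T^{n^2+\eps}.
\]
Apply H\"older's inequality to \eqref{eq:Sv}, with the exponent $4^d$ and its conjugate, which is at most $2$. We get
\[
S_v\ll H^{4n+2}T^{\delta+\eps}\Delta^{-4^{-d}}=H^{2-3n}T^{\delta+\eps}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weyl}]
By Propositions \ref{prop:pivot}, \ref{prop:TK} and \ref{prop:Sv}, we have $S(\alpha)\ll T^{\delta+\eps}H^{-n/2}$. By \ref{ss:par},
\[
H^{n/2}=Q^{\rho/(7168\cdot4^dd^2Rn)}\geq Q^{\eta\rho/n}.\qedhere
\]
\end{proof}

\section{Appendix}

We first bound the rank from below.

\begin{lemma}\label{lem:rank}
Let $g_1,g_2\in G(\C)$, and put $F(M)=\ft\big(g_1\smat0M00g_2\big)$ for $M\in\mathrm M_n(\C)$.
\begin{enumerate}[(i)]
\item Suppose $d\geq2$, and let $b$ be the codimension of the locus where $\mathrm dF_1,\ldots,\mathrm dF_R$ are dependent. Then $\rho\geq\min(b/2-R,\ b^2/(128n^2))$.
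\item Suppose $d=1$, and every nontrivial linear combination of the $F_\nu$ has the form $\mathrm{Tr}(AM)$ with $\operatorname{rank}A\geq n/2$. Then $\rho\geq n^2/128$.
\end{enumerate}
\end{lemma}

\begin{proof}
For real $a\geq0$, the symmetric matrices of corank $>a$ have codimension $\geq a^2/2$ in $\Sy$.

(i) Take $a=b/(8n)$, and fix $X,Y$ of corank $\leq a$. The subspace $W=X\,\mathrm M_n(\C)\,Y$ has codimension $s\leq2an=b/4$. A point $(C,X,Y)$ lies in $\Sigma(g_1,g_2)$ exactly when $XCY$ lies in the locus $W^*\subset W$ where the differentials of the $F_\nu|_W$ are dependent. For $\lambda\in\mathbb P^{R-1}$, consider the cone in $W$ where $\mathrm d(\lambda\cdot F|_W)=0$. Intersecting it with $s$ forms of degree $d-1\geq1$, we land in the locus $\mathrm d(\lambda\cdot F)=0$. So this cone has dimension $\leq n^2-b+s$. Varying $\lambda$, we see that $W^*$ has codimension $\geq b-2s-R\geq b/2-R$ in $W$. The remaining pairs $(X,Y)$ have codimension $\geq a^2/2$.

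(ii) Take $a=n/8$. If $X,Y$ have corank $\leq a$, then $YAX\neq0$, so no $(C,X,Y)$ lies in $\Sigma(g_1,g_2)$.
\end{proof}

\begin{proposition}\label{prop:rank}
If $f$ is nondegenerate and $n\geq4R$, then $\rho\geq n^2/256$.
\end{proposition}

\begin{proof}
The zero locus of $\ft$ in the homogeneous space $O_k$ is smooth of codimension $R$, or empty. The matrices $\smat0M00$ with $M$ of rank $k$ form a smooth subvariety of $O_k$. By Kleiman's theorem \cite{Kle}, a general translate of the latter is transverse to the former, for all $k$. Let $F$ be as in Lemma \ref{lem:rank} for such a general $(g_1,g_2)$. At each nonzero zero $M$ of $F$, the $\mathrm dF_\nu$ are then independent on the tangent space to the matrices of the same rank as $M$.

Suppose $d\geq2$. The cone where the $\mathrm dF_\nu$ are dependent meets $\{F=0\}$ only at the origin. So $b\geq n^2-R$, and Lemma \ref{lem:rank} (i) applies.

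Suppose $d=1$, and a nontrivial combination $\mathrm{Tr}(AM)$ of the $F_\nu$ has $A$ of corank $k$. On the rank one locus, this combination has a critical point at every $xy^t$ with $Ax=0$ and $y^tA=0$. These points form a cone over $\mathbb P^{k-1}\times\mathbb P^{k-1}$, on which $F$ has a nonzero zero if $2k-2\geq R$. Hence $k<R/2+1\leq n/2$, and Lemma \ref{lem:rank} (ii) applies.
\end{proof}

The next statement is a standard consequence of mixing, as in \cite{DRS,EM,Mau,GN}. We include the proof to have the form we need.

\begin{proposition}\label{prop:count}
There are $\kappa_0>0$ and a Radon measure $\mu$ on $\mathrm M_{2n}(\R)$, homogeneous of degree $\delta$ and given by a smooth positive density on $O_n(\R)$, with the following property. For $w$ supported in a fixed ball, $q\geq1$ and $g_0\in G(\Z/q)$,
\[
\sum_{g\in\Gamma,\ g\equiv g_0\,(q)}w(g/T)=\frac{T^\delta}{\#G(\Z/q)}\int w\,\mathrm d\mu+O(\|w\|_{C^1}T^{\delta-\kappa_0}),
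\]
with an implied constant depending only on $n$ and the ball.
\end{proposition}

\begin{proof}
Normalize the Haar measure so that $\Gamma\backslash G(\R)$ has volume one. In the Cartan coordinates $g=k\,\mathrm{diag}(a,a^{-1})\,k'$, with $a_1>\cdots>a_n>1$, it is a constant multiple of
\[
\prod_{i<j}(a_i^2+a_i^{-2}-a_j^2-a_j^{-2})\prod_i(a_i^2-a_i^{-2})\frac{\mathrm da_i}{a_i}\ \mathrm dk\,\mathrm dk'.
\]
Put $a=Ts$, and treat the ranges $s_n\leq T^{-1/2}$ and $s_n>T^{-1/2}$ separately. We get
\[
\int w(g/T)\,\mathrm dg=T^\delta\int w\,\mathrm d\mu+O(\|w\|_{C^1}T^{\delta-1/2}),
\]
where $\mu$ is the image of a multiple of $\prod_{i<j}(s_i^2-s_j^2)\prod_is_i\,\mathrm ds\,\mathrm dk\,\mathrm dk'$ under the map $k\,\mathrm{diag}(s,0)\,k'$. As a limit of Haar measures, $\mu$ is invariant under $G(\R)^2$. It is therefore smooth and positive on the orbit $O_n(\R)$. The formula also shows that balls of radius $O(T)$ have volume $O(T^\delta)$, and so contain $O(T^\delta)$ points of $\Gamma$.

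Since $n\geq2$, there is $0<\kappa_1\leq1$ with the following property \cite{Cow,KS}. In every unitary representation of $G(\R)$ without nonzero invariant vectors, the matrix coefficients of smooth vectors are $O(\|g\|^{-\kappa_1})$ times Sobolev norms of a fixed order.

The map $\Gamma\to G(\Z/q)$ is onto. Let $\Gamma(q)$ be its kernel, and lift $g_0$ to $\Gamma$. Let $\phi\geq0$ be a bump function of integral one and of small radius $\epsilon_0$ at the identity. Put
\[
\phi_1(x)=\sum_{\gamma\in\Gamma(q)}\phi(\gamma x),\qquad\phi_0(x)=\sum_{\gamma\in\Gamma(q)g_0^{-1}}\phi(\gamma x).
\]
Unfolding gives
\[
\int w(g/T)\int_{\Gamma(q)\backslash G(\R)}\phi_1(x)\phi_0(xg)\,\mathrm dx\,\mathrm dg=\sum_{\gamma\in g_0\Gamma(q)}\iint\phi(x)\phi(y)\,w(x^{-1}\gamma y/T)\,\mathrm dx\,\mathrm dy.
\]
The right side differs from our sum by $O(\epsilon_0\|w\|_{C^1}T^\delta)$. The inner integral on the left is $1/\#G(\Z/q)+O(\epsilon_0^{-A}\|g\|^{-\kappa_1})$ for some constant $A$, uniformly in $q$. Take $\epsilon_0$ to be a small constant times $T^{-\kappa_1/(A+1)}$.
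\end{proof}

In the remaining lemmas we use two facts from the geometry of numbers \cite{Cas}. If a symmetric convex body in $\R^N$ contains $N$ independent points of a lattice, then it contains $O(\text{volume}/\text{covolume})$ lattice points. If the dual lattice has no nonzero vector of length $\leq\lambda$, then the lattice has $N$ independent vectors of length $O(1/\lambda)$.

\begin{lemma}\label{lem:matrices}
Let $1\leq H\leq T$ and $|v|\leq H$. Let $\mathcal C_v$ be the set of nonsingular integer matrices $C_1+yv^t$, where $C_1$ and $y$ are real with $\|C_1\|\ll T$ and $|y|\ll TH$.
\begin{enumerate}[(i)]
\item The set $\mathcal C_v$ is covered by $O(H^{2n})$ cubes of side $T$, and $\det C\ll H^2T^n$ on it.
\item If $\mathcal M\subset\Z^n$ has index $m$, then $O(H^{4n}T^{n^2}m^{-n})$ elements of $\mathcal C_v$ have all their rows in $\mathcal M$. The same holds for columns.
\item We have $\sum_{C\in\mathcal C_v}\iota(C)^2\ll H^{4n}T^{n^2+\eps}$.
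\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $y$ run over a $(T/H)$-net of its range. For the determinant, use $\det(C_1+yv^t)=\det C_1+v^t\mathrm{adj}(C_1)y$.

(ii) Suppose one such matrix exists. Its rows (or columns) are independent points of $\mathcal M$ in the sum of a ball of radius $O(T)$ and a symmetric segment of length $O(TH^2)$. This body has volume $O(H^2T^n)$. So every ball of radius $O(T)$ contains $O(H^2T^n/m)$ points of $\mathcal M$. Now apply (i).

(iii) The number of sublattices of $\Z_p^n$ with elementary divisors $p^{\lambda_1},\ldots,p^{\lambda_n}$, where $\lambda_1\geq\cdots\geq\lambda_n$, is at most $n!\,p^{\sum(n+1-2j)\lambda_j}$ by \cite[V (2.9)]{Mac}. So the number of sublattices of $\Z^n$ with elementary divisors $e_n\mid\cdots\mid e_1$ and index $m$ is
\[
\ll m^\eps\prod_je_j^{n+1-2j}=m^{n-1+\eps}\Big(\prod_je_j^{j-1}\Big)^{-2}.
\]
There are $O(m^\eps)$ choices of the $e_j$ for given $m$. Group the matrices by their row lattices and apply (ii). The sum is $\ll H^{4n}T^{n^2}\sum_{m\ll H^2T^n}m^{-1+\eps}$.
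\end{proof}

\begin{lemma}\label{lem:quadric}
Let $W$ be a nonzero integral linear form on $\Sy$ with coefficients of size $T^{O(1)}$. The number of nonsingular $C\in\mathrm M_n(\Z)$ with $\|C\|\ll T$ and $W\in\Lambda_C^*$ is $O(T^{n^2-n+1+\eps})$.
\end{lemma}

\begin{proof}
Let $x$ be the last row of $C$, and let $y$ be the vector of signed maximal minors of the first $n-1$ rows. Then $c=\det C=x\cdot y$, and $Cy$ is $c$ times the last standard basis vector. So $yy^t/c\in\Lambda_C$, and $c$ divides $W(yy^t)$.

Suppose $W(yy^t)\neq0$. Given the first $n-1$ rows, $c$ takes $O(T^\eps)$ values. For each value, the number of $x$ is at most the number of $x'\ll T$ with $x'\cdot y=0$. So the total is $O(T^\eps)$ times the number of singular integer matrices of norm $O(T)$. The latter number is $O(T^{n^2-n}\log T)$ by Katznelson's theorem \cite{Katz}.

Suppose $W(yy^t)=0$, and let $y_0$ be a primitive vector proportional to $y$. The first $n-1$ rows are independent vectors of the lattice $y_0^\perp$, which has covolume $|y_0|$. So $|y_0|\ll T^{n-1}$, and there are $O((T^{n-1}/|y_0|)^{n-1})$ choices for these rows. The quadric $W(y_0y_0^t)=0$ has $O(B^{n-1})$ integer points of size $\leq B$. Summing dyadically and allowing $O(T^n)$ choices of $x$, we get $O(T^{n^2-n+1}\log T)$.
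\end{proof}

\begin{lemma}\label{lem:good}
Fix $\bp$ as in \ref{ss:par}. For $\bze\in\prod_i\mathbb P^{n-1}(\F_{p_i})$, let
\[
\mathcal M(\bze)=\{x\in\Z^n:x\cdot\zeta_i\equiv0\ (\mathrm{mod}\ p_i)\text{ for all }i\}.
\]
Call $\bze$ \emph{good} if the dual of each $\Sy_{p_i}(\zeta_i)$ has no nonzero vector of length $\leq p_i^{1/(2r)}$, and the dual of $\mathcal M(\bze)$ has no nonzero vector of length $\leq q^{-2/n}$. The proportion of $\bze$ which are not good is $O(P^{-1/2})$. If $\bze$ is good, then each $\Sy_{p_i}(\zeta_i)$ has $r$ independent vectors of length $O(P^{-1/(2r)})$, and $\mathcal M(\bze)$ has $n$ independent vectors of length $O(q^{2/n})$.
\end{lemma}

\begin{proof}
The dual of $\Sy_p(\zeta)$ consists of the integral forms $W$ with $W(\zeta\zeta^t)\equiv0\pmod p$. There are $O(p^{1/2})$ nonzero $W$ of length $\leq p^{1/(2r)}$. Each defines a quadric containing a proportion $O(1/p)$ of $\mathbb P^{n-1}(\F_p)$.

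The dual of $\mathcal M(\bze)$ is $\Z^n+\sum\Z\zeta_i/p_i$. A nonzero vector in it of length $\leq q^{-2/n}$ has the form $x/q'$ in lowest terms, where $q'\mid q$ and $x\in\Z^n$. For each $q'$ there are $O(q'^nq^{-2})$ such $x$, and $x$ determines $\zeta_i$ for all $p_i\mid q'$. So the proportion of $\bze$ concerned is $O(q'q^{-2})=O(q^{-1})$. The last assertion follows from the second fact recalled above.
\end{proof}

\begin{lemma}\label{lem:variety}
Let $V\subset\C^N$ be an algebraic set of bounded complexity and codimension $\geq s$.
\begin{enumerate}[(i)]
\item For $B\geq1$, a cube of side $B$ contains $O(B^{N-s})$ integer points of $V$.
\item Let $\Lambda\subset\R^N$ be a lattice with $N$ independent vectors of length $O(\lambda)$, where $\lambda\leq1$. A fixed ball contains $O(\lambda^s/\mathrm{covol}(\Lambda))$ points of $\Lambda\cap V$.
\end{enumerate}
\end{lemma}

\begin{proof}
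(i) By B\'ezout's theorem we may assume $V$ is irreducible of bounded degree and positive dimension. Slice $V$ by the level sets of a coordinate which is not constant on it, and use induction on the dimension.

(ii) Let $b_1,\ldots,b_N$ be the short vectors, and let $B=\lceil1/\lambda\rceil$. Each point counted has $B^N$ expressions $y+\sum m_jb_j$ with $1\leq m_j\leq B$, where $y\in\Lambda$ lies in a larger fixed ball. There are $O(1/\mathrm{covol}(\Lambda))$ such $y$. For each of them, (i) allows $O(B^{N-s})$ tuples $m$.
\end{proof}

\end{document}
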